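\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\Art}{\operatorname{Art}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sym}[2]{\langle #1,\, #2 \rangle}

\begin{document}
\title{Merel's Uniform Boundedness Theorem via Hilbert Reciprocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Merel's uniform boundedness theorem which treats torsion points of every order, prime or not. We apply Hilbert reciprocity to values of elliptic functions at torsion points, and compute the local terms on the Tate curve using the Steinberg relation. A rational point of order $N$ then forces a relation between the sizes of a residue mod $N$ and of its inverse, and this relation fails for large $N$. The proof uses no modular curves, Jacobians, modular forms or complex multiplication, and none of Faltings' theorems.
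\end{abstract}

\maketitle

\section{Introduction}
Fix an integer $d \geq 1$, and consider elliptic curves $E$ over number fields $K$ of degree at most $d$. Merel \cite{Mer96} proved that their torsion subgroups are uniformly bounded.

\begin{theorem} \label{Main}
There is a number $C(d)$ such that $|E(K)_{\tors}| \leq C(d)$ for every number field $K$ of degree at most $d$ and every elliptic curve $E/K$.
\end{theorem}

The case $d=1$ is due to Mazur \cite{Maz77}, and other small degrees to Kamienny and Mazur \cite{Kam92, KM95}. Their proofs and Merel's have the same two steps. One finds a quotient of the modular Jacobian $J_0(p)$ with finitely many rational points, and one shows that a symmetric power of $X_0(p)$ maps to it by a formal immersion at a cusp. Merel obtains the finiteness from the theorems of Gross--Zagier \cite{GZ86} and Kolyvagin--Logachev \cite{KL90}. This bounds the prime orders. Prime powers require either Faltings' theorem on subvarieties of abelian varieties \cite{Fal91, Fre94} or Parent's extension of the method to $J_0(p^n)$ \cite{Par99}.

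Recently Yap \cite{Yap26} presented a more elementary construction of a rank zero quotient, found by GPT 6.2 Astra. It combines Artin reciprocity and the Tate curve with CM points, $p$-adic modular forms and $p$-adic integration. The proof then verifies the formal immersion criterion using the Hecke module of supersingular points, and appeals to Faltings' theorem for prime powers.

In this paper we remove both steps, and with them the separate treatment of prime powers. We work only with an elliptic curve and its torsion points. Besides the basic theory of elliptic curves, we use three classical tools: the formal properties of the Hilbert symbol, Tate's uniformization, and Kloosterman's elementary bound for his exponential sums.

\subsection{A simple case}
Suppose that $E/\Q$ has a rational point of prime order $p \geq 11$. Our reciprocity law then takes the following form (Proposition \ref{OverQ}). If $0 < \lambda, \bar\lambda < p$ are inverse mod $p$ and $\lambda \not\equiv \pm 1, \pm 2, \pm 1/2$, then
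\begin{equation} \label{eq:Thirds}
\lfloor 3\lambda/p \rfloor + \lfloor 3\bar\lambda/p \rfloor = 2.
\end{equation}
In words, inversion mod $p$ must exchange the first and last thirds of the interval $(0,p)$ and preserve the middle third, with at most six exceptions.

For $p = 11, 17, 19, 23$, this fails for $(\lambda,\bar\lambda) = (3,4), (3,6), (4,5), (4,6)$ respectively. For $p \geq 29$, choose $0<m<p$ with $9m \equiv -1 \pmod p$. Taking $\lambda = 9$ gives $m < p/3$, and taking $\lambda = 3$ then gives $3m < p/3$. Now $(p+9)/2$ lies in the middle third while its inverse $p-2m$ lies in the last, a contradiction. This recovers Mazur's theorem on points of prime order, apart from the earlier case $p=13$ of Mazur--Tate \cite{MT73}.

\subsection{The general case}
Throughout, $\ell$ is an odd prime and $|\ell| = 1/\ell$ on $\overline{\Q}_\ell$. Let $D \subseteq E(K)$ be a cyclic subgroup of order $N$ prime to $\ell$. We call $(E,D)$ \emph{cuspidal at $\ell$} if for each place $v \mid \ell$ there is a $u_v \in K_v$ with $0<|u_v|<1$, and a $K_v$-isomorphism of $E$ with the Tate curve of parameter $u_v^N$, under which $D$ is generated by the class of $u_v$. A standard local argument reduces Theorem \ref{Main} to bounding $N$ for such pairs.

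For $n \geq 1$ and $v \mid \ell$, put $\Lambda_{n,v} = \log \Nm_{K_v/\Q_\ell}(1-u_v^n)$ and define $\gamma_{n,v}$ by
\begin{equation} \label{eq:Gamma}
n\gamma_{n,v} = \begin{cases} (1-1/\ell)\,\Lambda_{n,v} & \text{if } \ell \nmid n, \\ \Lambda_{n,v} - \Lambda_{n/\ell,v} & \text{if } \ell \mid n. \end{cases}
\end{equation}
We will see that $\gamma_{n,v} \in \Z_\ell$. Write $\Lambda_n$ and $\gamma_n$ for the sums over all $v \mid \ell$. Let $B$ be the odd periodic function with $B(x) = x - \lfloor x \rfloor - 1/2$ for $x \notin \Z$ and $B(x) = 0$ for $x \in \Z$. Its values on $\frac1N\Z$ lie in $\frac{1}{2N}\Z \subset \Z_\ell$.

\begin{theorem} \label{Congruence}
Let $(E,D)$ be cuspidal at $\ell$. Let $M>1$ be a power of $\ell$ and $H$ a positive integer such that $\gamma_{n,v} \equiv 0 \pmod M$ for all $n>H$ and all $v \mid \ell$. Let $\lambda, \bar\lambda$ be integers with $\lambda\bar\lambda \equiv 1 \pmod N$, and assume that
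\begin{equation} \label{eq:Generic}
n_2 \not\equiv \pm\lambda n_1 \pmod N \quad \text{whenever } n_1,n_2 \geq 1 \text{ and } n_1+n_2 \leq H.
\end{equation}
Then
$$\sum_{n=1}^{H} (\gamma_n - \gamma_{\ell n}) \bigl( B(n\lambda/N) + B(n\bar\lambda/N) \bigr) \equiv 0 \pmod M.$$
\end{theorem}

To prove this, we attach to each $P \in D$ a function $f_P$ with divisor $N(-P)-N(P)$. We add up the Hilbert symbols of $f_P(Q_1)$ and $f_{\lambda P}(Q_2)$ over all $P \in D$ and all bases $(Q_1,Q_2)$ of $E[M]$. The places away from $\ell$ contribute zero, and the places above $\ell$ contribute the displayed sum, up to a unit.

Newton's identities allow us to choose $H$ in terms of $d$ and $\ell$ only, and then $M$ so that some $\gamma_n$ is nonzero mod $M$. As in \eqref{eq:Thirds}, the position of $\bar\lambda/N$ in $\mathbb{R}/\Z$ then restricts the position of $\lambda/N$. For large $N$ these two positions can be prescribed independently, so $N$ is bounded.

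\subsection{Further remarks}
The closest earlier argument is \cite[Section 2]{Yap26}, which treats large primes $p \equiv 2 \pmod 3$ over $\Q$. From it we take the idea of applying global reciprocity over division fields of $E$, in such a way that only the places above one prime contribute, to get a congruence for the Tate parameter. There the prime is $p$ and the functions have divisors at CM points. Here the prime is a fixed auxiliary one, and the $f_P(Q)$ are values of modular units.

Symbols of pairs of modular units were studied by Beilinson \cite{Bei86}, and our sum over bases is a specialization of Kato's zeta elements \cite{Kat04}, in a slightly different normalization. Kato's explicit reciprocity law relates these to products of weight one Eisenstein series, which span the forms of analytic rank zero modulo Eisenstein series by Borisov--Gunnells \cite{BG01}. The use of an explicit reciprocity law to constrain rational points goes back to Coates--Wiles \cite{CW77}. These results suggested Theorem \ref{Congruence}, but the proof uses none of them.

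Several smaller steps are also borrowed. Formula \eqref{eq:AH} goes back to Artin--Hasse \cite{AH28}. The identity \eqref{eq:ThreeTerm} is classical \cite[Exercise 2]{CF67}; see \cite{SV24} for its connection with modular symbols. The reduction to cuspidal pairs is the one used by Parent \cite{Par99}, who credits the isogeny step to Oesterl\'e. Our use of Newton's identities is modelled on Kamienny's formal immersion criterion. Merel and Parent already use inverse residues lying in prescribed intervals, in order to prove the independence of Hecke operators.

\subsection{AI disclosure}
The argument was found and written up by an AI system. It has not been refereed or formally verified.

\section{Computing Hilbert symbols} \label{sec:Symbols}
Let $M>1$ be a power of $\ell$, and let $L$ be a local field of characteristic zero containing $\mu_M$. The Hilbert symbol of order $M$ is
$$(a,b)_L = \Art_L(a)(b^{1/M})/b^{1/M} \in \mu_M \qquad (a,b \in L^\times),$$
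where $\Art_L$ sends uniformizers to geometric Frobenius elements. We use the following standard facts \cite[Chapters IV--VI]{Neu99}.
\begin{enumerate}
\item[(H1)] The symbol is bimultiplicative and antisymmetric, and satisfies the Steinberg relation $(a,1-a)_L=1$. Since $M$ is odd, $(a,a)_L=1$.
\item[(H2)] It is trivial if $L$ is archimedean. It is trivial on pairs of units if the residue characteristic is not $\ell$.
\item[(H3)] If $L'/L$ is finite, $a \in L'^\times$ and $b \in L^\times$, then $(a,b)_{L'} = (\Nm_{L'/L}a,b)_L$. If $\mu_{\ell M} \subset L$, the $\ell$th power of the symbol of order $\ell M$ is the symbol of order $M$.
\item[(H4)] If $L$ is finite over $\Q_\ell$ and $a$ is a unit, then $\Art_L(a)$ raises $\ell$-power roots of unity to the power $\Nm_{L/\Q_\ell}a$.
\item[(H5)] For nonzero $a,b$ in a number field containing $\mu_M$, almost all the local symbols are $1$, and their product over all places is $1$.
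\end{enumerate}

Suppose that $A = \prod L$ is a finite product of such fields, and that $\zeta \in A$ is a primitive $M$th root of unity in each factor. For $a,b \in A^\times$, write $(a,b)_L = \zeta^{c_L}$ and set
$$\sym{a}{b} = \sym{a}{b}_A = \sum_L c_L \in \Z/M\Z.$$
This depends only on $a$ and $b$ modulo $M$th powers. If $A$ is a $\Q_\ell$-algebra and $a$ has absolute value $1$ in each factor, then (H4) gives $c_L = (\Nm_{L/\Q_\ell}a-1)/M$. As $\ell$ is odd, $\log(1+x) \equiv x \pmod{M^2}$ for $x \in M\Z_\ell$, and hence
\begin{equation} \label{eq:AH}
\frac1M \log \Nm_{A/\Q_\ell} a \in \Z_\ell, \qquad \sym{a}{\zeta} = \frac1M \log \Nm_{A/\Q_\ell} a \bmod M.
\end{equation}

For a finite place $v$ and $u \in K_v^\times$, we will apply this to the \'etale algebra
$$A_M(u) = K_v[\zeta,w]/(\Phi_M(\zeta),\, w^M-u),$$
where $\Phi_M$ is the cyclotomic polynomial. For the rest of this section, let $v \mid \ell$, $u=u_v$ and $A = A_M(u)$. We call $w^n\zeta^i$ a \emph{monomial of degree $n$}, and we put
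$$\det(w^n\zeta^i,\, w^m\zeta^k) = nk-im \in \Z/M\Z.$$

\begin{proposition} \label{Linear}
Each $\gamma_{n,v}$ lies in $\Z_\ell$. If $x,y$ are monomials, $x$ has degree $n \geq 1$ and $\det(x,y)$ is prime to $\ell$, then
$$\sym{1-x}{y} = \det(x,y)\,\gamma_{n,v}.$$
\end{proposition}

\begin{proof}
Let $x = w^n\zeta^i$, where $n \geq 1$ and $i$ are not both divisible by $\ell$. It suffices to show that $\gamma_{n,v} \in \Z_\ell$ and that
$$\sym{1-x}{\zeta} = n\gamma_{n,v}, \qquad \sym{1-x}{w} = -i\gamma_{n,v}.$$
Consider the images of $x$ under the $M\varphi(M)$ homomorphisms $A \to \overline{K}_v$ over $K_v$. If $\ell \nmid n$, they are the $M$th roots of $u^n$, each taken $\varphi(M)$ times. If $\ell \mid n$, they are the $M$th roots of $u^n$ which are not $(M/\ell)$th roots of $u^{n/\ell}$, each taken $M$ times. So $\Nm_{A/K_v}(1-x)$ equals
$$(1-u^n)^{\varphi(M)} \qquad \text{or} \qquad \bigl((1-u^n)/(1-u^{n/\ell})\bigr)^{M}$$
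respectively. By \eqref{eq:AH}, we get $n\gamma_{n,v} \in \Z_\ell$ and the first formula.

Put $\kappa_M = \sym{1-x}{w}$. The relation $\sym{1-x}{x}=0$ gives
\begin{equation} \label{eq:Kappa}
n\kappa_M + i \cdot n\gamma_{n,v} \equiv 0 \pmod M,
\end{equation}
which finishes the proof if $\ell \nmid n$.

If $\ell \mid n$, we keep $n$ and $i$ fixed and let $M$ vary. Let $\zeta',w'$ be the generators of $A' = A_{\ell M}(u)$, which contains $A$ via $\zeta = \zeta'^\ell$ and $w = w'^\ell$. The element $x' = w'^n\zeta'^i = w^{n/\ell}\zeta'^i$ lies in $A[\zeta']$. The norm of $w'$ from $A'$ to $A[\zeta']$ is $w$. Since $\ell \nmid i$, the norm of $1-x'$ from $A[\zeta']$ to $A$ is $1-x'^\ell = 1-x$. Hence (H3) gives, with all three symbols of order $M$,
$$\kappa_{\ell M} \bmod M = \sym{1-x'}{w'}_{A'} = \sym{1-x'}{w}_{A[\zeta']} = \sym{1-x}{w}_A = \kappa_M.$$
Thus the $\kappa_M$ define an element $\kappa \in \Z_\ell$. As \eqref{eq:Kappa} holds for every $M$, we have $\kappa = -i\gamma_{n,v}$. This is the second formula, and it shows that $\gamma_{n,v} \in \Z_\ell$ because $\ell \nmid i$.
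\end{proof}

\begin{proposition} \label{Quadratic}
Suppose that $\gamma_{n,v} \equiv 0 \pmod M$ for all $n>H$. Let $x,y$ be monomials of positive degree with $\det(x,y)$ prime to $\ell$ and $\deg x + \deg y > H$. Then $\sym{1-x}{1-y} = 0$.
\end{proposition}

\begin{proof}
We use descending induction on $\deg x+\deg y$. When this is large enough, one of $1-x$ and $1-y$ is so close to $1$ that it is an $M$th power. In general, the Steinberg relation for
$$\frac{1-x}{1-xy} + \frac{x(1-y)}{1-xy} = 1$$
expands to
\begin{equation} \label{eq:ThreeTerm}
\sym{1-x}{1-y} = \sym{1-x}{1-xy} + \sym{1-xy}{1-y} + \sym{1-xy}{x}.
\end{equation}
The pairs $(x,xy)$ and $(xy,y)$ have the same determinant as $(x,y)$ and larger total degree, so the first two terms vanish by induction. The third vanishes by Proposition \ref{Linear}, since $\deg(xy)>H$.
\end{proof}

\section{Proving the congruence} \label{sec:Congruence}
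We keep the notation and hypotheses of Theorem \ref{Congruence}. For $P \in D$, let $f_P \in K(E)$ be the function with
$$\operatorname{div} f_P = N(-P)-N(P), \qquad f_P(O)=1.$$
In particular $f_O=1$. The ordered bases $(Q_1,Q_2)$ of $E[M]$ form a finite Galois set. Let $R$ be the algebra of Galois equivariant $\overline{K}$-valued functions on it, which is a finite product of number fields. Then $R^\times$ contains all the $f_P(Q_1)$ and $f_P(Q_2)$. It also contains the Weil pairing $e_M(Q_1,Q_2)$, which we take as our root of unity. For each place $v$ of $K$, set
$$S_v = \sum_{P \in D} \sym{f_P(Q_1)}{f_{\lambda P}(Q_2)}_{R \otimes_K K_v}.$$
Applying (H5) to each factor of $R$ gives
\begin{equation} \label{eq:Reciprocity}
\sum_v S_v = 0.
\end{equation}

To compute $S_v$, we recall Tate's uniformization \cite{Tat95}, \cite[Chapter V]{Sil94}. If $v$ is a finite place at which $j(E)$ is not integral, then $E(\overline{K}_v) \simeq \overline{K}_v^\times/q^{\Z}$ for some $q \in K_v$ with $0<|q|<1$. This isomorphism is Galois equivariant up to a character $\chi$ with values in $\pm1$, and $\chi$ is trivial exactly when the reduction is split multiplicative. Define the homomorphism
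$$\rho \colon E(\overline{K}_v) \to \Q/\Z, \qquad \rho(z) = \log|z|/\log|q|.$$
The rational functions on $E$ are the $q$-periodic meromorphic functions of $z$. The function
$$\theta(z) = \prod_{n \geq 0}(1-q^nz)\prod_{n \geq 1}(1-q^n/z)$$
has simple zeros along $q^\Z$ and satisfies $\theta(qz) = \theta(1/z) = -\theta(z)/z$. If $P \neq O$ is represented by $\pi$, with $\pi^N = q^a$, it follows that
\begin{equation} \label{eq:Theta}
f_P(z) = (-1)^N q^{-a} z^{2a} \left(\frac{\theta(\pi z)}{\theta(z/\pi)}\right)^{N}.
\end{equation}
Indeed, the right side is $q$-periodic, has the correct divisor, and equals $1$ at $z=1$.

\begin{proposition} \label{Units}
Let $v \nmid \ell$ be a finite place, let $P \in D$, and let $Q \in E(\overline{K}_v)$ have order $M$. Suppose either that $j(E)$ is integral at $v$, or that it is not and $2\rho(P)=0$. Then $|f_P(Q)| = 1$.
\end{proposition}

\begin{proof}
We may assume $P \neq O$. In the first case, extend $K_v$ so that $Q$ is rational and $E$ has good reduction. On the smooth model, the divisor of $f_P$ is $N(-P)-N(P)$ plus $c$ times the special fibre. Since $f_P \circ [-1] = 1/f_P$, we have $c=-c$, so $c=0$. The reduction of $Q$ has order $M$, while those of $\pm P$ are killed by $N$. So the section $Q$ does not meet the divisor of $f_P$.

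In the second case, choose $\pi$ with $|\pi|^2 = |q|^k$ and $k \in \{0,1\}$, and put $\pi' = q^k/\pi$. Then $|\pi'| = |\pi|$, and \eqref{eq:Theta} becomes $f_P(z) = \pm(\theta(\pi z)/\theta(\pi' z))^N$. Represent $Q$ by $z$ with $|q| < |\pi z| \leq 1$. All factors of the two theta products are units, except possibly $1-\pi z$ and $1-\pi' z$ when $|\pi z|=1$. As $M$ and $N$ are coprime, this only happens when $|\pi|=|z|=1$. Then $\pi, \pi'$ are $N$th roots of unity and the reduction of $z$ has order $M$, so these two factors are units as well.
\end{proof}

Now let $v$ be any place of split multiplicative reduction, possibly above $\ell$. The bases of $E[M]$ on which $\rho$ takes the values $(1/M,0)$ are the pairs $(t,\zeta)$ with $t^M=q$ and $\zeta$ a primitive $M$th root of unity. We fix the sign convention for the Weil pairing so that $e_M(t,\zeta)=\zeta$ on the Tate curve \cite[Section 8.8]{KM85}.

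On an arbitrary basis, $\rho$ takes values $(b_1/M,b_2/M)$, where $(b_1,b_2)$ lies in the set $\mathcal{B}$ of pairs of residues mod $M$ which are not both divisible by $\ell$. For each such pair, fix integer representatives and integers $i_1,i_2$ with $b_1i_2-b_2i_1 \equiv 1 \pmod M$. Then
$$(t,\zeta) \mapsto (z_1,z_2) = (t^{b_1}\zeta^{i_1},\, t^{b_2}\zeta^{i_2})$$
is a Galois equivariant bijection onto the bases with these values of $\rho$, and it preserves the Weil pairing. Hence $R \otimes_K K_v$ is a product, indexed by $\mathcal{B}$, of copies of
$$A = A_M(q) = K_v[\zeta,t]/(\Phi_M(\zeta),\, t^M-q).$$
In each copy $Q_1,Q_2$ are represented by $z_1,z_2$, and the chosen root of unity is $\zeta$. Therefore
\begin{equation} \label{eq:LocalSum}
S_v = \sum_{P \in D}\ \sum_{(b_1,b_2) \in \mathcal{B}} \sym{f_P(z_1)}{f_{\lambda P}(z_2)}_A.
\end{equation}

For $x \in \frac1N\Z/\Z$, put $s(x,b) = B(x+b/M)+B(x-b/M)$. This is odd in $x$, and in particular $s(0,b)=0$.

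\begin{proposition} \label{Expansion}
Let $P \in D$ be represented by $\pi \in K_v^\times$, with $\rho(P) \neq 0$, and let $z = t^b\zeta^i$. Then $Ns(\rho(P),b)$ is an integer and, modulo $M$th powers in $A^\times$,
$$f_P(z) \equiv z^{Ns(\rho(P),b)} \prod_{\eps,\delta = \pm1}\ \prod_{\substack{\xi \in \pi^{\eps}z^{\delta}q^{\Z} \\ |\xi|<1}} (1-\xi)^{N\eps\delta}.$$
\end{proposition}

The $M$th powers form an open subgroup, so only finitely many factors matter.

\begin{proof}
The elements $-1$ and $q=t^M$ are $M$th powers in $A$. So is $\pi$, because $\pi^N=q^a$ and $N$ is prime to $M$. Put $x=a/N$ and $y=b/M$. Since $x \notin \Z$ and the denominators are coprime, $y \pm x \notin \Z$. The functional equation of $\theta$ now gives
$$\theta(\pi^{\pm1}z) \equiv z^{-\lfloor y \pm x \rfloor}\prod_{\xi}(1-\xi),$$
where $\xi$ runs over the elements of absolute value less than $1$ in the coset $\pi^{\pm1}zq^\Z$ and in its inverse. Substituting in \eqref{eq:Theta}, the exponent of $z$ is
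\[
2a - N\lfloor y+x \rfloor + N\lfloor y-x \rfloor = N\bigl(B(y+x)-B(y-x)\bigr) = Ns(x,b). \qedhere
\]
\end{proof}

Write $M' = M/\ell$. The distribution relation $\sum_{b \bmod m} B(x+b/m) = B(mx)$ gives
\begin{equation} \label{eq:Distribution}
\sum_{b \bmod M} s(x,b) = 2B(Mx), \qquad \sum_{b \bmod M,\ \ell \mid b} s(x,b) = 2B(M'x).
\end{equation}
Consequently
$$\sum_{(b_1,b_2) \in \mathcal{B}} s(x,b_1)s(\lambda x,b_2) = 4B(Mx)B(\lambda Mx) - 4B(M'x)B(\lambda M'x).$$
Put $x=\rho(P)$ and sum over $P \in D$. The result is zero, as multiplication by $M$ and by $M'$ both permute $D$. Since $\sym{z_1}{z_2} = \sym{t}{\zeta}$ is independent of $(b_1,b_2)$, we obtain
\begin{equation} \label{eq:MainTerm}
\sum_{P \in D}\ \sum_{(b_1,b_2) \in \mathcal{B}} \sym{z_1^{Ns(\rho(P),b_1)}}{z_2^{Ns(\rho(\lambda P),b_2)}} = 0.
\end{equation}

We can now evaluate every $S_v$.

\begin{proposition} \label{Away}
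If $v \nmid \ell$, then $S_v=0$.
\end{proposition}

\begin{proof}
If $v$ is archimedean, or $j(E)$ is integral at $v$, this follows from (H2) and Proposition \ref{Units}. The same applies if $j(E)$ is not integral and $\chi \neq 1$, because every rational point $P$ then satisfies $\rho(P) = -\rho(P)$.

There remains the split multiplicative case. Note that $\rho(P)=0$ if and only if $\rho(\lambda P)=0$. Such $P$ contribute zero to \eqref{eq:LocalSum}, again by Proposition \ref{Units}, and also to \eqref{eq:MainTerm}. For the other $P$ we use Proposition \ref{Expansion}. Each $1-\xi$ is a principal unit, hence an $M$th power as $v \nmid \ell$. So $S_v$ is the sum in \eqref{eq:MainTerm}.
\end{proof}

\begin{proposition} \label{Above}
If $v \mid \ell$, then
$$S_v = 8N^3 \sum_{n=1}^{H} (\gamma_{n,v}-\gamma_{\ell n,v}) \bigl(B(n\lambda/N)+B(n\bar\lambda/N)\bigr).$$
\end{proposition}

\begin{proof}
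Here $q=u_v^N$. As $N$ is prime to $M$, setting $t=w^N$ identifies $A$ with the algebra $A_M(u_v)$ of Section \ref{sec:Symbols}. Then $z_1,z_2$ are monomials with $\det(z_1,z_2)=N$. The point $O$ contributes nothing, and the other $P \in D$ are represented by $\pi = u_v^a = w^{Ma}$ with $0<a<N$, so that $\rho(P) = a/N$.

Expand $f_P(z_1)$ and $f_{\lambda P}(z_2)$ by Proposition \ref{Expansion}, and call their factors $1-\xi_1$ and $1-\xi_2$. For given signs $\eps,\delta$, the $\xi_1$ are the monomials $w^n\zeta^{\delta i_1}$ with
\begin{equation} \label{eq:Degrees}
n \geq 1, \qquad n \equiv \eps Ma + \delta Nb_1 \pmod{MN}.
\end{equation}
The $\xi_2$ are described in the same way, with $\lambda a, b_2, i_2$ in place of $a,b_1,i_1$. The sum \eqref{eq:LocalSum} breaks into four kinds of terms.

\smallskip
(1) The terms in $\sym{z_1}{z_2}$ add up to zero by \eqref{eq:MainTerm}.

\smallskip
(2) Each $\sym{1-\xi_1}{1-\xi_2}$ is zero. Indeed $\det(\xi_1,\xi_2) = \pm N$, and the degrees satisfy $n_2 \equiv \pm\lambda n_1 \pmod N$. Hence $n_1+n_2>H$ by \eqref{eq:Generic}, and Proposition \ref{Quadratic} applies.

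\smallskip
(3) Let $\xi_1$ have signs $\eps,\delta$ and degree $n$. Then $\det(\xi_1,z_2)=\delta N$, so Proposition \ref{Linear} and the oddness of $s$ give
$$\sym{(1-\xi_1)^{N\eps\delta}}{z_2^{Ns(\lambda a/N,b_2)}} = N^3 \gamma_{n,v}\, s(\eps\lambda a/N,b_2).$$
Fix $\eps$ and $\delta$. By the Chinese remainder theorem, each $n \geq 1$ with $N \nmid n$ satisfies \eqref{eq:Degrees} for exactly one pair $(a,b_1)$, and $\ell \mid b_1$ if and only if $\ell \mid n$. So $b_2$ runs over all residues if $\ell \nmid n$, and over those prime to $\ell$ if $\ell \mid n$. By \eqref{eq:Distribution} and the congruence $\eps Ma \equiv n \pmod N$,
$$\sum_{b_2} s(\eps\lambda a/N,b_2) = \begin{cases} 2B(n\lambda/N) & \text{if } \ell \nmid n, \\ 2B(n\lambda/N) - 2B((n/\ell)\lambda/N) & \text{if } \ell \mid n. \end{cases}$$
The right side is zero when $N \mid n$, so we may include those $n$ too. Summing over $n$ and the four choices of signs, these terms contribute
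$$8N^3\sum_{n \geq 1}(\gamma_{n,v}-\gamma_{\ell n,v})B(n\lambda/N),$$
and the summands with $n>H$ vanish mod $M$.

\smallskip
(4) For the terms in $\sym{z_1}{1-\xi_2}$, reindex the sum by replacing $P$ with $\bar\lambda P$. If $\xi_2$ has signs $\eps,\delta$ and degree $n$, then
$$\sym{z_1}{1-\xi_2} = -\det(\xi_2,z_1)\gamma_{n,v} = \delta N\gamma_{n,v}.$$
So the computation in (3) applies with the indices $1,2$ exchanged, and gives the same expression with $\bar\lambda$ in place of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Congruence}]
Insert Propositions \ref{Away} and \ref{Above} into \eqref{eq:Reciprocity}, and divide by the $\ell$-adic unit $8N^3$.
\end{proof}

We record the special case stated in the introduction. It is not needed for Theorem \ref{Main}.

\begin{proposition} \label{OverQ}
Suppose that $E/\Q$ has a rational point $P$ of prime order $p \geq 11$. Then \eqref{eq:Thirds} holds whenever $0<\lambda,\bar\lambda<p$ are inverse mod $p$ and $\lambda \not\equiv \pm1,\pm2,\pm1/2$.
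\end{proposition}

\begin{proof}
Take $\ell=3$. The reduction mod $3$ has at most $7$ points, so $p$ divides the order of the component group, and the reduction is split multiplicative \cite[VII.3.1, VII.6.1]{Sil09}. Some multiple of $P$ has $\rho = 1/p$, and it is represented by a $u \in \Q_3$ with $u^p=q$. Thus $(E,\langle P \rangle)$ is cuspidal at $3$.

Let $M=1/|u|$. Since $u^k/k \in 3u\Z_3$ for $k \geq 2$, formula \eqref{eq:Gamma} gives $\gamma_1 \equiv \gamma_3 \equiv u/3 \pmod M$, and $\gamma_n \equiv 0$ for all other $n$. Theorem \ref{Congruence} with $H=3$ then says that $B(3\lambda/p)+B(3\bar\lambda/p) \equiv 0 \pmod 3$. So the left side of \eqref{eq:Thirds} is congruent to $2$ mod $3$, and it lies between $0$ and $4$.
\end{proof}

\section{Ruling out large orders}
We first choose $H$ and $M$ so that Theorem \ref{Congruence} is not vacuous. Fix a positive integer $H = H(d,\ell)$ such that
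\begin{equation} \label{eq:H}
\ell^{k/d} \geq \ell^4 dk \quad \text{for all integers } k > H/\ell.
\end{equation}
In particular, all such $k$ exceed $d$.

\begin{proposition} \label{ChooseM}
Let $[K:\Q] \leq d$ and let $(E,D)$ be cuspidal at $\ell$. There is a power $M>1$ of $\ell$ such that $\gamma_{n,v} \equiv 0 \pmod M$ for all $n>H$ and all $v \mid \ell$, while $\gamma_n \not\equiv 0 \pmod M$ for some $n$.
\end{proposition}

\begin{proof}
Let $r = \max_{v \mid \ell}|u_v|$, so that $0<r \leq \ell^{-1/d}$. Take $M$ to be the power of $\ell$ with
$$\ell d r^{-d} < M \leq \ell^2 d r^{-d}.$$
We have $\Lambda_{n,v}/n = -\sum_{k} \Tr_{K_v/\Q_\ell}(u_v^k)/k$, where $k$ runs over the positive multiples of $n$. Hence \eqref{eq:Gamma} gives $|\gamma_{n,v}| \leq \max_{k \geq n/\ell} \ell kr^k$. For $k>H/\ell$, \eqref{eq:H} shows that
$$\ell k r^k \leq \ell k\, r^d\, \ell^{-(k-d)/d} \leq r^d/(\ell^2d) \leq 1/M.$$
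This proves the first assertion.

Suppose that $\gamma_n \equiv 0 \pmod M$ for all $n$. By \eqref{eq:Gamma} and induction, $\Lambda_n \in M\Z_\ell$ for all $n$. List the images of the $u_v$ under all $\Q_\ell$-embeddings $K_v \to \overline{\Q}_\ell$, for all $v \mid \ell$. Let $p_k$ and $e_k$ be the power sums and elementary symmetric functions of these $[K:\Q]$ numbers. M\"obius inversion gives $p_k = -\sum_{j \geq 1}\mu(j)\Lambda_{jk}/j$. Only squarefree $j$ occur, so
$$|p_k| \leq \ell/M < r^d/d \qquad (k \geq 1).$$
If exactly $m$ of the numbers have absolute value $r$, then $1 \leq m \leq d$ and $|e_m|=r^m$. So $|me_m| \geq r^d/d$. This contradicts Newton's identity $me_m = \sum_{k=1}^m (-1)^{k-1}e_{m-k}p_k$.
\end{proof}

The next statement is well known.

\begin{proposition} \label{Inverses}
Let $I,J \subset \mathbb{R}$ be intervals of positive length. For all sufficiently large $N$, there are integers with $\lambda\bar\lambda \equiv 1 \pmod N$, $\lambda/N \in I$ and $\bar\lambda/N \in J$.
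\end{proposition}

\begin{proof}
For fixed integers $(a,b) \neq (0,0)$ and $\epsilon>0$, Kloosterman \cite{Klo27} proved that
$$\sum_{\lambda \in (\Z/N\Z)^\times} e^{2\pi i(a\lambda+b\bar\lambda)/N} = O(N^{3/4+\epsilon});$$
see also \cite[Corollary 11.12]{IK04} for a sharper bound. This is $o(\varphi(N))$. By Weyl's criterion, the points $(\lambda/N,\bar\lambda/N)$ equidistribute in $(\mathbb{R}/\Z)^2$ as $N \to \infty$.
\end{proof}

\begin{theorem} \label{CuspidalBound}
If $[K:\Q] \leq d$ and $(E,D)$ is cuspidal at $\ell$, then $N=|D|$ is bounded in terms of $d$ and $\ell$.
\end{theorem}

\begin{proof}
Take $M$ from Proposition \ref{ChooseM}, and let $h \leq H$ be the largest index with $\gamma_h \not\equiv 0 \pmod M$. Put $c_n = \gamma_n-\gamma_{\ell n}$. Then $c_h \not\equiv 0$, and $c_n \equiv 0$ for $n>h$. For $m$ prime to $\ell$, formula \eqref{eq:Gamma} gives the telescoping sum
$$\sum_{j \geq 0} \ell^jm\,c_{\ell^jm} = m\gamma_m + \Bigl(1-\frac1\ell\Bigr)\sum_{j \geq 1}\ell^jm\,\gamma_{\ell^jm} = \Bigl(1-\frac1\ell\Bigr)\lim_{j \to \infty}\Lambda_{\ell^jm} = 0.$$
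Hence $\sum_{n \leq H} nc_n \equiv 0 \pmod M$, and the linear part of $B$ drops out of Theorem \ref{Congruence}. For $N>H$ and $\lambda$ satisfying \eqref{eq:Generic}, we are left with
\begin{equation} \label{eq:Floors}
\sum_{n=1}^{H} c_n\bigl(\lfloor n\lambda/N \rfloor + \lfloor n\bar\lambda/N \rfloor + 1\bigr) \equiv 0 \pmod M.
\end{equation}

We now move $\lambda/N$ across $1/h$ while keeping $\bar\lambda/N$ near $0$. Let $\eta = 1/(4H^2)$ and $I=[\eta,2\eta]$. There are at most $H$ possibilities for $h$. So by Proposition \ref{Inverses}, once $N$ exceeds a bound depending only on $H$, we have $H/N<\eta$ and there are two inverse pairs $(\lambda_+,\bar\lambda_+)$ and $(\lambda_-,\bar\lambda_-)$ with
$$\lambda_\pm/N \in 1/h \pm I, \qquad \bar\lambda_\pm/N \in I.$$
Let $1 \leq n \leq H$. Then $nI \subseteq [\eta,1/(2H)]$, while $n/h$ is either an integer or at distance at least $1/H$ from $\Z$. Thus $n\lambda_\pm/N$ is at distance at least $\eta>H/N$ from $\Z$, so both $\lambda_+$ and $\lambda_-$ satisfy \eqref{eq:Generic}. Moreover $\lfloor n\bar\lambda_\pm/N \rfloor=0$, and
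$$\lfloor n\lambda_+/N \rfloor - \lfloor n\lambda_-/N \rfloor = \begin{cases} 1 & \text{if } h \mid n, \\ 0 & \text{otherwise.} \end{cases}$$
Subtracting the two instances of \eqref{eq:Floors} gives $c_h \equiv 0 \pmod M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\ell \in \{3,5\}$, and let $D_0 \subseteq E(K)$ be cyclic of order prime to $\ell$. We will bound $|D_0|$ in terms of $d$. This suffices: every positive integer divides the product of its prime-to-$3$ part and its prime-to-$5$ part, so $E(K)_{\tors}$ will lie in $E[m]$ for some $m$ depending only on $d$.

The residue fields $k_v$ at the places $v \mid \ell$ satisfy $\prod_v |k_v| \leq \ell^d$. Suppose first that the reduction at one of these places is not split multiplicative. Then the points of $E(K_v)$ with nonsingular reduction form a subgroup of index at most $4$, and reduction is injective on its prime-to-$\ell$ torsion \cite[VII.2.1, VII.3.1, VII.6.1]{Sil09}. Hence $|D_0| \leq 4(2\ell^d+1)$.

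Otherwise $E$ is a Tate curve at every $v \mid \ell$. The kernel of $\rho$ on $D_0$ consists of roots of unity in $K_v$ of order prime to $\ell$, so it has fewer than $|k_v|$ elements. Let $D_1 \subseteq D_0$ be generated by these kernels, for all $v \mid \ell$. Then $|D_1| \leq \ell^d$, and by Theorem \ref{CuspidalBound} it remains to show that $(E/D_1,D_0/D_1)$ is cuspidal at $\ell$.

Fix $v \mid \ell$, let $N = |D_0/D_1|$, and let $\Gamma_1 \subseteq \Gamma_0 \subset K_v^\times$ be the preimages of $D_1$ and $D_0$. Both are finitely generated of rank one, and by the choice of $D_1$ they have the same torsion subgroup $\mu_e$. So the $e$th power map sends $\Gamma_0$ onto $u^{\Z}$ for some $u \in K_v$ with $0<|u|<1$, and sends $\Gamma_1$ onto $u^{N\Z}$. It induces a $K_v$-isogeny of Tate curves \cite{Tat95}
$$\overline{K}_v^\times/q^{\Z} \to \overline{K}_v^\times/u^{N\Z}, \qquad z \mapsto z^e.$$
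The kernel is $D_1$ and the image of $D_0$ is generated by $u$, as required.
\end{proof}

\end{document}
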